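# Uniruled fibrations on Fano double spaces and hypersurfaces of arbitrary index

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any smooth Fano double cover of $\mathbb P^n$ of index $r$. If $n\ge 16r+9$, we prove that $\operatorname{Bir}X=\operatorname{Aut}X$ and that every rational fibration of $X$ with uniruled fibres factors through $\mathbb P^n$. If $n>Cr^2$, where $C$ is an absolute constant, the base of such a fibration has dimension at most $r-1$, which is sharp. We prove the same bound for very general Fano hypersurfaces. This establishes, in that range, the dimension bound conjectured by Pukhlikov.

## 1. Introduction

We work over $\mathbb C$. A *uniruled fibration* on $X$ is a dominant rational map $X\dashrightarrow S$ whose general fibre is irreducible and uniruled. Every Mori fibre space or rationally connected fibre space birational to $X$ gives one.

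We consider two families of Fano $n$-folds of index $r\ge1$:

* *double spaces*, the double covers of $\mathbb P^n$ branched over a smooth hypersurface of degree $2(n+1-r)$;
* smooth hypersurfaces of degree $n+2-r$ in $\mathbb P^{n+1}$.

In both cases a general linear projection to $\mathbb P^{r-1}$ is a uniruled fibration. The basic question is whether a larger base can occur. Pukhlikov conjectured that $\dim S\le r-1$ for all rationally connected fibre space structures on smooth Fano hypersurfaces of degree at least $\lfloor (n+5)/2\rfloor$ [P3, Conjecture 1].

**Previous results.** For $r=1$ both families are birationally superrigid, by work of Iskovskikh–Manin, Pukhlikov, de Fernex and others [IM, P1, dF].

For $r=2$, Pukhlikov classified the rationally connected fibre space structures and proved $\operatorname{Bir}=\operatorname{Aut}$ for general double spaces with $n\ge5$ [P2] and general hypersurfaces with $n\ge14$ [P3]. His later papers [P4] allow singularities but retain conditions of general position. In [P2] he expects these conditions to be unnecessary for smooth double spaces.

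For $r\ge3$ much less is known:

* Very general members are stably irrational in wide ranges [Ok, BBPZ].
* Kollár [K2] excluded conic bundles, the case $\dim S=n-1$, on very general hypersurfaces of degree at least about $3n/4$. See [Fi] for the latest bound.
* There are higher-index examples with trivial birational automorphism group in positive characteristic [CS]. Over $\mathbb C$, the same method excludes birational automorphisms of finite order [CJS].

To my knowledge, neither a bound on $\dim S$ in terms of $r$ nor the finiteness of $\operatorname{Bir}X$ was known in these families for any $r\ge3$.

**Theorem A.** *Let $X$ be any smooth double space of dimension $n$ and index $r$, with $n\ge16r+9$.*

1. *$\operatorname{Bir}X=\operatorname{Aut}X$.*
2. *Every uniruled fibration $X\dashrightarrow S$ factors through $X\to\mathbb P^n$ and has $\dim S\le 2r-1$. In particular, $X$ is not rational and is not birational to a conic bundle.*

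**Theorem B.** *There is an absolute constant $C$ with the following property. Let $X$ be any smooth double space, or a very general hypersurface, of dimension $n$ and index $r$. Then every uniruled fibration $X\dashrightarrow S$ satisfies*
$$\dim S\le r-1+\frac{Cr^2}{n}.$$
*In particular, if $n>Cr^2$, the largest possible value of $\dim S$ is exactly $r-1$.*

We do not optimize the constants, so the low dimensions covered by [P2, P3] are not recovered. For hypersurfaces we treat only very general members, and we do not determine $\operatorname{Bir}X$. We also do not classify the fibrations with $\dim S=r-1$. The second half of [P3, Conjecture 1] predicts that they are linear projections. That statement needs modification: for $r=3$, two general pencils of hyperplanes give a fibration over $\mathbb P^1\times\mathbb P^1$.

**Method.** We do not classify maximal singularities. Instead we compare a linear system on a double cover with its Galois conjugate. If their singularities differ, a jump of multiplier ideals produces a subvariety that splits in the cover and has very negative canonical class. We show that no such subvariety exists, which gives Theorem A. For Theorem B we construct adjoint forms on the fibres from their conormal bundles. Hypersurfaces are then handled by a variant of Mori's degeneration to double covers [Mo], which Kollár used in [K2].

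The use of log canonical thresholds and vanishing theorems in birational rigidity follows [dFEM, Zh]. Lemma 3.2 is a classical argument, going back to Sakai [Sa].

## 2. Notation and quoted results

The letter $H$ denotes the hyperplane class and all its pull-backs. A divisor is *$\mathbb Q$-effective* if it is $\mathbb Q$-linearly equivalent to an effective divisor. A curve class is *movable* if it is non-negative on effective divisors. Constants in $O(\cdot)$ are absolute. We write $n\gg r$ for $n\ge C_0r$, with $C_0$ a sufficiently large absolute constant.

Valuations are positive multiples of divisorial valuations. The log discrepancy $A_Y(v)$ is homogeneous in $v$. For a valuation on a finite extension of $\mathbb C(Y)$, it means the log discrepancy of the restriction.

### The double covers

We treat two cases together.

* **(D)** $Y=\mathbb P^n$, $W$ is any form of degree $d=2(n+1-r)$ defining a smooth hypersurface, and $Q=1$. We assume $n\ge16r+9$.
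* **(H)** $d=n+2-r$ and $d_0=\lfloor d/2\rfloor$. The forms $G,W,Q$ on $\mathbb P^{n+1}$ are general of degrees $d_0$, $d$, $d-2d_0$, with $Q=1$ if $d$ is even. We put $Y=\{G=0\}$ and assume $n\gg r$.

We also write $W,Q$ for the divisors of these forms on $Y$. Put $e=(d+\deg Q)/2$ and $\iota=e+r$. Then $K_Y=-\iota H$ and $\iota>n/2$.

Until Section 8, $X$ is the double cover $y^2=WQ$ of $Y$. It has $K_X=-rH$ and is smooth, except for transversal $A_1$ singularities over $W\cap Q$. In particular it is canonical and $\mathbb Q$-factorial. By the Grothendieck–Lefschetz theorem, $\operatorname{Pic}X=\mathbb ZH$.

### Quoted results

We use Kawamata–Viehweg vanishing, Nadel vanishing and subadditivity of multiplier ideals [La]. We also use the minimal model program [BCHM], adjunction and its inversion [K1], and dlt modifications of pairs with arbitrary effective boundary [FH]. In addition we need the following.

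**(T)** [Ta, Theorem 4.1]. Let $E$ be a smooth prime divisor on a smooth projective variety $T$. Let $L\sim_{\mathbb Q}A+B$ be an integral divisor, where $A$ is ample, $B\ge0$, $E\not\subset\operatorname{Supp}B$ and $(E,B|_E)$ is klt. Then for every $\ell>0$, all sections of $\ell(K_E+L|_E)$ extend to sections of $\ell(K_T+E+L)$.

**(P)** Let $E\to\mathbb P^N$ be a morphism from a normal projective variety, and let $\Delta\ge0$ with $K_E+\Delta$ $\mathbb Q$-Cartier. Suppose that on the generic fibre of the Stein factorization the pair is lc and $K_E+\Delta$ is $\mathbb Q$-effective. Then there is a smooth projective model $g\colon E\dashrightarrow Z$ of the Stein factorization such that $K_E+\Delta+H-g^*K_Z$ is $\mathbb Q$-effective.

This is twisted weak positivity ([Ca, Theorem 4.13], [Fu, Theorem 1.1]), together with the bigness of $H$ on $Z$. One applies it to smooth models $\hat E\to Z$, chosen by flattening so that every divisor with image of codimension at least two in $Z$ is exceptional over $E$.

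**(M)** [MM, BDPP]. Let $Z$ be smooth and projective, $H$ big and base point free, and $\beta>0$. If $K_Z+\beta H$ is not pseudo-effective, a general point of $Z$ lies on a rational curve of $H$-degree less than $2\dim Z/\beta$.

**(K)** [Ka]. Let $f$ be a $(K+\Delta)$-negative extremal contraction of a klt pair. Let $Z$ be a component of its exceptional locus, or the whole variety if $f$ is of fibre type. Then $Z$ is covered by contracted rational curves $\ell$ with $-(K+\Delta)\cdot \ell\le2(\dim Z-\dim f(Z))$.

**(L)** [K1, Theorem 18.22]. If $V$ is $\mathbb Q$-factorial and $(V,D_1+\dots+D_s)$ is lc, with the $D_i$ effective integral divisors, then every component of $\bigcap D_i$ has codimension at least $s$.

## 3. Subvarieties on which the cover splits

**Lemma 3.1.** *Let $V$ be smooth and projective, $H$ big and base point free, and $P$ a nef integral divisor. Let $B$ be a $\mathbb Q$-divisor with simple normal crossing (snc) support, and $\lambda$ an integer with $\lambda H-B$ nef. Put $L=K_V+P-\lfloor B\rfloor$. If $0\le p<\dim V$ and $H^0(L+(\lambda+p+1)H)=0$, then*
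$$H^i(L+jH)=0\qquad\text{for }1\le i\le p\text{ and all }j\in\mathbb Z.$$

*Proof.* For $j>\lambda$ this is Kawamata–Viehweg vanishing. We use induction on $p$, the case $p=0$ being empty.

Let $V_1\in|H|$ be general and put $L_1=(L+H)|_{V_1}$, a divisor of the same form on $V_1$. Consider
$$0\to \mathcal O(L+jH)\to \mathcal O(L+(j+1)H)\to \mathcal O_{V_1}(L_1+jH)\to0.$$
Taking $j=\lambda+p$ gives $H^0(L_1+(\lambda+p)H)=0$. Together with the induction hypothesis, this shows that $H^{i-1}(L_1+jH)=0$ for $1\le i\le p$ and $j\le\lambda$. For these $i,j$, the group $H^i(L+jH)$ therefore injects into $H^i(L+(j+1)H)$. Descending induction on $j$ finishes the proof. ∎

For a smooth complete intersection, let $\hat\Omega$ be the degree zero part of the cotangent bundle of the punctured affine cone. It contains $\Omega$ as the kernel of contraction with the Euler field. The bundle $\mathcal E=\hat\Omega$ has a presentation
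$$0\to\mathcal A\to\mathcal B\to\mathcal E\to0, \tag{3.1}$$
where $\mathcal B=\bigoplus\mathcal O(-\deg x_i)\,dx_i$ is indexed by the coordinates and $\mathcal A=\bigoplus\mathcal O(-\deg f_j)$ by the equations. This also applies to a double space, with $y$ a coordinate of degree $e$.

**Lemma 3.2.** *Let (3.1) be an exact sequence of vector bundles on a projective variety, with $\mathcal A,\mathcal B$ sums of bundles $\mathcal O(-jH)$, $j\ge0$, and $H$ base point free. Suppose $H^i(L-jH)=0$ for $1\le i\le p$ and $j\ge0$. Then:*

1. *Every section of $\Lambda^p\mathcal E\otimes L$ lifts to $\Lambda^p\mathcal B\otimes L$.*
2. *The lift is unique if $H^0(\mathcal A\otimes\Lambda^{p-1}\mathcal B\otimes L)=0$.*
3. *If $H^0(L)=0$, then $H^0(\Lambda^p\mathcal E\otimes L)=0$.*

*Proof.* Tensor the following resolution with $L$ and take cohomology:
$$0\to\operatorname{Sym}^p\mathcal A\to\dots\to\mathcal A\otimes\Lambda^{p-1}\mathcal B\to\Lambda^p\mathcal B\to\Lambda^p\mathcal E\to0.\qquad∎$$

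Let $h\colon Z\to T$ be a morphism of smooth varieties, generically finite onto a subvariety of codimension $p$. Pull-back of forms of degree $\dim Z$ defines a nonzero section of
$$h^*\Omega_T^p\otimes\mathcal O(K_Z-h^*K_T).$$
We call it the *conormal form*. At a general point it spans the top exterior power of the conormal space.

**Proposition 3.3.** *Let $Q'$ be a form of the same degree as $Q$. Let $h\colon Z\to Y$ be a morphism from a smooth projective variety, generically finite onto its image. Suppose that $h^*Q'\ne0$ and that $h^*(WQ')$ is the square of a section of $eH$, possibly zero. Then $K_Z+NH$ is $\mathbb Q$-effective for $N=n-8r-4$ in case (D), and for every integer $N\ge0.49n$ in case (H).*

*Proof.* Suppose not. A general projection to $\mathbb P^{\dim Z}$ shows that $K_Z+(\dim Z+1)H$ is effective. Hence $\dim Z\ge N$.

*Case (D).* The map $h$ lifts to $X$, with image of codimension $p\le8r+4\le N-1$. Its conormal form is a nonzero section of $\Lambda^p\hat\Omega_X\otimes\mathcal O(K_Z+rH)$. Lemma 3.1 applies with $P=B=0$ and $\lambda=0$. Since $H^0(K_Z+rH)=0$, this contradicts Lemma 3.2(3).

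*Case (H).* Put $j=\lfloor n/4\rfloor$, and let $Z_j$ be a general linear section of $Z$ of codimension $j$. The big and nef divisor $H$ is a sum of an ample divisor and an arbitrarily small effective one. So (T), applied $j$ times, shows that $K_{Z_j}+(N-j)H$ is not $\mathbb Q$-effective. Thus $K_{Z_j}+(N-j-1)H$ is not pseudo-effective. Since $N-j-1>2n/9$, statement (M) gives a rational curve of degree at most $8$ through a general point of $Z_j$.

On the normalizations, the map from this curve to its image in $Y$ has at most $14$ branch points. The form $Q'$ has at most $8$ zeros on the normalization of the image. Therefore the image is *special* in the following sense. It is a rational curve in $Y$ of degree at most $8$, on whose normalization $W$ is zero or has at most $22$ zeros of odd multiplicity.

Fix a general $x\in h(Z)$. A general linear space of codimension $j$ through $x$ contains a special curve through $x$. Containing a given curve imposes at least $j$ conditions on such a space. So for some $\delta\le8$, the special curves of degree $\delta$ through $x$ form a family of dimension at least $j$. Consequently, $8$-tuples of distinct special curves of degree $\delta$ with a common point form a family of dimension at least $8j\ge2n-8$.

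We now count these tuples in another way. Tuples of eight parametrized rational curves of degree $\delta$ in $\mathbb P^{n+1}$, with a common value at $0$, depend on at most $(n+2)(1+8\delta)$ parameters. Consider those that are birational onto distinct images. For $l\ge64$, the restriction map
$$H^0(\mathbb P^{n+1},\mathcal O(l))\to H^0(\mathbb P^1,\mathcal O(\delta l))^{\oplus8}$$
has cokernel of dimension $O(1)$. To see this, project the union birationally to a plane curve of degree $8\delta$ and use the Hilbert function of that curve.

Being special therefore imposes at least $8\delta(d_0+d/2)-O(1)$ conditions on $(G,W)$. We have $d_0+d/2\ge n+1-r$. For general $(G,W)$, the special tuples thus form a family of dimension at most $n+O(r)$. This is a contradiction for $n\gg r$. ∎

## 4. Descent of linear systems

**Theorem 4.1.** *Let $M\subset H^0(X,mH)$ be a linear system without fixed components. Let $\tilde X\to X$ be a resolution on which its moving part $\tilde M$ is free. Suppose that a movable class $\gamma$ on $\tilde X$ satisfies*
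$$H\cdot\gamma=1,\qquad K_{\tilde X}\cdot\gamma<0,\qquad \tilde M\cdot\gamma\le1.$$
*Then $M\subset H^0(Y,mH)$.*

*Proof.* **Step 1: valuations.** Let $E_i$ be the exceptional divisors of $\tilde X\to X$ with $\gamma_i=E_i\cdot\gamma>0$. Put $v_i=\gamma_i\operatorname{ord}_{E_i}$. For every nonzero form $g$ on $X$,
$$\sum v_i(g)\le\deg g,\qquad\text{while}\qquad \sum v_i(M)\ge m-1. \tag{4.1}$$

The discrepancies $a_i=a(E_i,X)\ge0$ satisfy $\sum\gamma_ia_i<r$. Let $v=\operatorname{ord}_{E_i}$. The ramification formula gives
$$A_Y(v)=a_i+1+\tfrac12v(W)+\tfrac12v(Q).$$
Since $W$ is smooth, $v(W)\le A_Y(v)$. Since $X$ is smooth outside $Q=0$, we have $1\le a_i+v(Q)$. Hence $A_Y(v)\le4a_i+3v(Q)$, and
$$\sum A_Y(v_i)\le\rho:=4r+3\deg Q. \tag{4.2}$$

If $Q=1$, put $Y'=U=Y$ and $Q'=1$. Otherwise take a general linear form $Q'$, let $Y'$ be the double cover $z^2=QQ'$ of $Y$, and let $U=\{Q'\ne0\}\subset Y'$. In both cases $U$ is smooth, $Y'$ is canonical and $\mathbb Q$-factorial, and
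$$K_{Y'}=-\iota'H,\qquad \iota'=\iota-\deg Q,\qquad A_{Y'}\le A_Y.$$

If $Y'\ne Y$, replace each $v_i$ by its two conjugate extensions to $\mathbb C(Y')(y)$, each multiplied by $1/2$. The two may coincide. Then (4.2) and the second inequality of (4.1) are unchanged. Taking norms shows that the first inequality of (4.1) holds for forms on $Y'$. All the $v_i$ have centres meeting $U$.

Let $\sigma$ be the involution $y\mapsto-y$ over $Y'$. Let $\mathfrak b,\mathfrak c\subset\mathcal O_{Y'}$ be the ideals generated by the norms $f\cdot\sigma f$, for $f\in M$ and for $f\in M+\sigma M$ respectively. Then
$$v(\mathfrak b)=v(M)+v(\sigma M),\qquad v(\mathfrak b)-v(\mathfrak c)=|v(M)-v(\sigma M)|.$$
Define
$$\theta=\sup_v\frac{|v(M)-v(\sigma M)|}{A_{Y'}(v)},$$
where $v$ runs over the valuations whose centres meet $U$. This is finite because $\mathfrak b$ has positive log canonical threshold. In Steps 2 and 3 we prove that $\theta\le1$.

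**Step 2: a jump along a split divisor.** Suppose $\theta>1$. Choose a rational $t>1/\theta$ with $t(2+\theta\rho)\le2+\rho$. Some $v$ centred in $U$ satisfies $tv(\mathfrak c)<tv(\mathfrak b)-A_{Y'}(v)$.

For divisible $\ell$, subadditivity on $U$ gives $\mathfrak c^{\ell t}\subset\mathcal J(\mathfrak c^{\ell t})\subset\mathcal J(\mathfrak c^t)^\ell$. Thus
$$v(\mathcal J(\mathfrak c^t))\le tv(\mathfrak c)<tv(\mathfrak b)-A_{Y'}(v)\le v(\mathcal J(\mathfrak b^t)).$$
So on some open set $U_1\subset U$ there is a function $u\in\mathcal J(\mathfrak c^t)\setminus\mathcal J(\mathfrak b^t)$.

Take a log resolution $T\to Y'$ with $\mathfrak b\mathcal O_T=\mathcal O_T(-D)$. The divisor $D$ is exceptional and $2mH-D$ is free. Choose a small, general, effective exceptional $\mathbb Q$-divisor $F$ with $H-F$ ample, and put $B_s=sD+F$. We may assume that

* $\lfloor B_0\rfloor=0$ and $\lfloor B_t\rfloor=\lfloor tD\rfloor$;
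* for each $s\in[0,t]$, at most one component of $B_s$ has an integer coefficient.

Let $s\in(0,t]$ be the first value at which the inequality $\operatorname{div}u+K_{T/Y'}\ge\lfloor B_s\rfloor$ fails over $U_1$. It fails along a unique prime divisor $E$, and
$$t\operatorname{ord}_E\mathfrak c<\operatorname{ord}_Eu+A_{Y'}(E)=\operatorname{ord}_EB_s\le t\operatorname{ord}_E\mathfrak b.$$
Hence $\operatorname{ord}_E\mathfrak c\ne\operatorname{ord}_E\mathfrak b$, so $\operatorname{ord}_E$ has two distinct extensions to $\mathbb C(Y')(y)$. This field is $\mathbb C(Y')(\sqrt{WQ'})$. It follows that $WQ'$ restricts to a square on $E$, possibly zero. Its square root is algebraic over the function field of the centre of $E$. Therefore Proposition 3.3 applies to every smooth projective model $Z$ of the Stein factorization of $E\to Y$.

**Step 3: the contradiction.** Put $j=\lceil2ms\rceil+1$ and
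$$L=jH-\lfloor B_s\rfloor=(jH-B_s)+\{B_s\}.$$
Here $jH-B_s$ is ample and $E\not\subset\operatorname{Supp}\{B_s\}$. The leading term of $u$ along $E$ gives a nonzero section of $K_E+L|_E$ on the generic fibre over $Z$.

Let $N=\iota'-2\rho-5$. This equals $n-8r-4$ in case (D), and is at least $0.49n$ in case (H). By Proposition 3.3, $K_Z+NH$ is $\mathbb Q$-effective. By (P), so is $K_E+L|_E+(N+1)H$. By (T), so is $K_T+E+L+(N+1)H$.

Thus for some $\ell>0$ there is a nonzero form $g$ on $Y'$ of degree $\ell(j+N+1-\iota')$ with
$$\operatorname{div}_Tg\ \ge\ \ell\bigl(\lfloor B_s\rfloor-E-K_{T/Y'}\bigr)\ \ge\ \ell\Bigl(sD-\sum_{E'}A_{Y'}(E')E'\Bigr),$$
where $E'$ runs over the exceptional divisors. Since $(T,\sum E')$ is lc, we get $v(g)\ge\ell(sv(\mathfrak b)-A_{Y'}(v))$ for every valuation $v$.

By (4.1), (4.2) and the definition of $\theta$, we have $\sum v_i(\mathfrak b)\ge2m-2-\theta\rho$. Applying (4.1) to $g$ gives
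$$j+N+1-\iota'\ \ge\ 2ms-s(2+\theta\rho)-\rho\ \ge\ 2ms-2\rho-2.$$
The left side is $j-2\rho-4$, and $j<2ms+2$. This contradiction proves $\theta\le1$.

**Step 4: conclusion.** Write $f\in M$ as $f_0+yf_1$, where $f_0,f_1$ are forms on $Y$ of degrees $m$ and $m-e$. Suppose $f_1\ne0$. We have $2yf_1=f-\sigma f$. Also $v(y)\le A_Y(v)/2$, since $(Y,W+Q)$ is lc. As $\theta\le1$, we obtain
$$v_i(f_1)\ge v_i(M)-\tfrac32A_Y(v_i).$$
Summing over $i$ gives $m-e\ge m-1-\frac32\rho$. This is false, because $e>1+\frac32\rho$. Hence $f_1=0$. ∎

## 5. Proof of Theorem A

### Birational automorphisms

In case (D), let $\chi\in\operatorname{Bir}X$ and let $M$ be the transform of $|H|$ under $\chi^*$. On a resolution of $\chi$, put
$$\gamma=\tilde M^{n-1}/(H\cdot\tilde M^{n-1}).$$
We have $\tilde M^n=2$ and $K_{\tilde X}\cdot\tilde M^{n-1}=-2r$, and $H\cdot\tilde M^{n-1}$ is a positive even integer. So Theorem 4.1 applies, and $\chi^*$ maps $\mathbb C(\mathbb P^n)$ into itself. This subfield and its image both have index two in $\mathbb C(X)$. Hence $\chi$ induces a birational self-map $\chi_0$ of $\mathbb P^n$.

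The map $\chi_0$ permutes the divisorial valuations that ramify in $\mathbb C(X)$. Among them, $\operatorname{ord}_W$ is the only one whose divisor is not uniruled: $W$ is of general type, and all the others are exceptional over $\mathbb P^n$. So on a resolution of $\chi_0$, the two strict transforms of $W$ are the same divisor $\tilde W$.

The pair $(\mathbb P^n,W)$ is canonical. Therefore the moving part of $|K+\tilde W|$ is the pull-back of $|\mathcal O(d-n-1)|$ under either projection. As $d>n+1$, the map $\chi_0$ is linear. Since $X$ is the normalization of $\mathbb P^n$ in $\mathbb C(X)$, the map $\chi$ is biregular.

### Fibrations

This subsection applies to both (D) and (H). Let $X\dashrightarrow S$ be a uniruled fibration with $k=\dim S\ge1$.

Let $M$ be the pull-back of a sufficiently divisible very ample system on a projective model of $S$. Let $\gamma$ be the normalized class of a general member of a covering family of rational curves in the fibres. Then $\tilde M\cdot\gamma=0$, and Theorem 4.1 gives $\mathbb C(S)\subset\mathbb C(Y)$.

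Choose a log resolution $\tilde Y\to Y$ of $W+Q$ on which the map to $S$ is a morphism. Let $V$ be a general fibre. The map $h\colon V\to Y$ is birational onto a subvariety of codimension $k$. We again write $W,Q$ for their pull-backs to $V$, and put
$$\mathcal K=K_{\tilde Y/Y}|_V\sim K_V+\iota H,\qquad R=\lfloor(W+Q)/2\rfloor.$$

For a prime divisor $E\subset V$, let $a_E,w_E,q_E$ be its coefficients in $\mathcal K,W,Q$. There are two possibilities:

* $a_E=0$, and then $w_E+q_E\le1$;
* $E$ comes from an exceptional divisor over $Y$, and then $a_E\ge w_E$ because $(Y,W)$ is canonical.

In particular $R\le(\mathcal K+Q)/2$.

The corresponding fibre of $X\dashrightarrow S$ is birational to the double cover of $V$ branched along the reduced snc divisor $W+Q-2R$. This cover has canonical singularities, and its canonical class is the pull-back of $K_V+eH-R$. It is uniruled, so $K_V+eH-R$ is not pseudo-effective. From now on $\gamma$ denotes a movable class on $V$ with
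$$H\cdot\gamma=1,\qquad (K_V+eH-R)\cdot\gamma<0. \tag{5.1}$$
Since $K_V+eH\sim\mathcal K-rH$, we get $\mathcal K\cdot\gamma-r<(\mathcal K\cdot\gamma+\deg Q)/2$. That is,
$$\mathcal K\cdot\gamma<2r+\deg Q. \tag{5.2}$$

In case (D), the divisor $\mathcal K-kH\sim K_V+(\dim V+1)H$ is effective. Hence $k\le\mathcal K\cdot\gamma<2r$. This completes the proof of Theorem A. ∎

## 6. Transversality in small codimension

From now on $n\gg r$ in both cases. Put
$$\alpha=\iota-2r-4\ge n/3,\qquad b=\lfloor n/100\rfloor.$$

**Lemma 6.1.** *Let $(V,\Delta)$ be a klt pair with $V$ smooth and projective. Let $h\colon V\to Y$ be generically finite onto a subvariety not contained in $W$. Suppose that $K_V+\Delta+\alpha H$ is not pseudo-effective.*

*Let $E\subset V$ be a prime divisor with $\operatorname{codim}_Yh(E)\le b$. Then every effective $\Gamma\sim_{\mathbb Q}K_V+\Delta+jH$, with $j\in\mathbb Q$, satisfies*
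$$\operatorname{ord}_E\Gamma>\operatorname{ord}_E(\Delta+\tfrac12W)-1.$$

*Proof.* Let $(V_1,\Delta_1)$ be a $\mathbb Q$-factorial minimal model of $(V,\Delta)$ over $Y$. Then $K_{V_1}+\Delta_1$ is semiample over $Y$. On a common resolution, $K_V+\Delta=K_{V_1}+\Delta_1+\Phi$, where $\Phi\ge0$ is exceptional over $V_1$. The pull-back of $\Gamma$ is at least $\Phi$. So it suffices to prove that $(V_1,\Delta_1+\frac12W)$ is klt over the generic point of $h(E)$.

Suppose not, and let $c\le1/2$ be the log canonical threshold of $W$ over that point. A dlt modification of $(V_1,\Delta_1+cW)$ contains a normal divisor $E'$ of coefficient one whose image in $Y$ contains $h(E)$. This image lies in $W$, because $(V_1,\Delta_1)$ is klt. Let $Z\subset V_1$ be the centre of $E'$. It has codimension at most $b$ in $V_1$.

**Step 1.** *A general point of $Z$ lies on a projective subvariety $Z_0\subset Z$ of dimension $b+1$ on which $H$ is ample and $K_{V_1}+\Delta_1\equiv-\alpha'H$, with $\alpha'\ge\alpha$.*

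By the cone theorem, $K_{V_1}+\Delta_1+2nH$ is nef. Run a $(K_{V_1}+\Delta_1+\alpha H)$-MMP with scaling of $H$. It ends with a Mori fibre space, and the transform of $H$ is positive on every contracted ray.

Let $\mathrm{Bs}_i$ be the base locus of the transformed hyperplane system on the $i$-th model $V_i$. It contains all flipped loci and the images of all contracted divisors. So $V_i\setminus\mathrm{Bs}_i$ is an open subset of $V_1$. The pair consisting of $\Delta_1$ and $\alpha$ general hyperplanes is lc, and it stays lc during the MMP. By (L), $\operatorname{codim}\mathrm{Bs}_i\ge\alpha$.

Let $f$ be the first contraction, defined on some $V_i$, whose exceptional locus contains the transform of $Z$. It may be the final fibration. Let $Z^+\supset Z$ be a component of that locus.

If $\mathrm{Bs}_i\cap Z^+$ dominates $f(Z^+)$, then $\dim f(Z^+)\le\dim V-\alpha$. Otherwise a general curve given by (K) avoids $\mathrm{Bs}_i$, and so has $H$-degree at least one. This gives $\dim f(Z^+)\le\dim V-\alpha/2$.

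In either case a general fibre of $f|_Z$ has dimension at least $\alpha/2-b\ge b+1$. It meets $\mathrm{Bs}_i$ in codimension at least $\alpha-b>b+1$. A general complete intersection of dimension $b+1$ in this fibre avoids $\mathrm{Bs}_i$, and is the required $Z_0$.

**Step 2.** Write $(K_{V_1}+\Delta_1+cW)|_{E'}=K_{E'}+\Delta'$ by adjunction, with $\Delta'\ge0$. On the generic fibre of $E'\to h(E')$, this pair is lc and $K_{E'}+\Delta'$ is semiample. Let $g\colon E'\dashrightarrow T$ be given by (P), and let $\pi\colon\hat E\to E'$ be a resolution on which $g$ is a morphism. Then
$$\pi^*(K_{E'}+\Delta'+H)\sim_{\mathbb Q}g^*K_T+\Theta,\qquad \pi_*\Theta\ge0.$$

The variety $T$ maps generically finitely onto a subvariety of $W$ of codimension $p<b$. Pull back its conormal form to a section $\omega$ of $\Omega_W^p\otimes\mathcal O(g^*K_T-K_W)$ on $\hat E$.

Let $\omega_l$ be a nonzero coefficient of $\omega$ in a local frame on $W$. The divisor $\operatorname{div}\omega_l+\Theta$ is $\mathbb Q$-linearly trivial over $E'$, and its push-forward is effective. Hence it is effective.

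Choose a smooth projective $(b+1)$-fold $\Sigma\to\hat E$ through a general point, generically finite over some $Z_0$, on which the pull-back $\Theta_\Sigma$ has snc support. By the preceding paragraph, $\omega$ gives a nonzero section of $\Lambda^p\hat\Omega_W\otimes L$ on $\Sigma$, where
$$L=g^*K_T-K_W+\lfloor\Theta_\Sigma\rfloor.$$
Since $K_W=(d-\iota)H$, we have
$$-L\equiv\bigl((1-c)d-\iota+\alpha'-1\bigr)H+\{\Theta_\Sigma\}.$$
The coefficient of $H$ is at least $d/2-2r-5>0$. Kawamata–Viehweg vanishing and Serre duality give $H^i(\Sigma,L-jH)=0$ for $0\le i\le b$ and $j\ge0$. This contradicts Lemma 3.2(3). ∎

## 7. The sharp bound for the double covers

**Theorem 7.1.** *There is an absolute constant $C_1$ with the following property. In cases (D) and (H), assume $n\gg r$ and put $\eta=C_1r^2/n$. Then every uniruled fibration on $X$ has $\dim S<r+\eta$. If $\eta\le1/3$, then $\dim S\le r-1$.*

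We may assume $\eta\le r$. Composing a uniruled fibration with a dominant rational map, and taking the Stein factorization, gives another uniruled fibration. So it suffices to treat $1\le k=\dim S\le2r+1$. We use $V,\mathcal K,R,\gamma$ from Section 5.

### Adjoint forms on the fibre

Let $P$ be either zero or a pencil on $V$ without fixed components and with $P\cdot\gamma\le1$. Put $p=k$ in the first case and $p=k+1$ in the second.

Take a smooth birational model $V^+\to V$ on which $P$ becomes free and $W+Q$ has snc support. On $V^+$ the letter $P$ denotes the free pencil. Pushing forward to $V$ and using (5.2), we see that
$$K_{V^+}+2P+\{Q/2\}+\alpha H\quad\text{is not pseudo-effective.} \tag{7.1}$$

Put $L_0=K_{V^+}+2P+\iota H$. We define a nonzero section $\omega$ of $h^*\Omega_Y^p\otimes L_0$. If $P=0$, it is the conormal form of $V^+\to Y$. Otherwise it corresponds to the map $h^*\Omega_Y^{n-p}\to\mathcal O(K_{V^+}+2P)$ given by pulling back a form and wedging with the differential of $V^+\to\mathbb P^1$.

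By (7.1) and Lemmas 3.1 and 3.2, $\omega$ lifts to
$$\tilde\omega=\sum_{|I|=p}g_I\,dx_I,\qquad g_I\in H^0(V^+,L_0-pH).$$
If $Q$ is linear, take it to be one of the coordinates. Let $\Lambda$ be the span of those $g_I$ for which $dx_I$ does not involve $dQ$. If $Q=1$, let $\Lambda$ be the span of all the $g_I$.

We have $\Lambda\ne0$. Indeed, at a point where $Q\ne0$, the subspace $\Omega_Y\subset\hat\Omega_Y$ injects into $\hat\Omega_Y/\langle dQ\rangle$.

**Lemma 7.2.** *The moving part of $\Lambda$, pushed forward to $V$, satisfies*
$$0\le\operatorname{Mov}(\Lambda)\cdot\gamma<r-p+2P\cdot\gamma+\eta.$$

*Proof.* Put
$$\lambda=\alpha-p-1,\qquad c=(\lambda-1)/d,\qquad B=cW+\tfrac12Q\ \text{ on }V^+.$$
Then $\lambda H-B$ is nef, and $c=\frac12-\varepsilon$ with $0<\varepsilon=O(r/n)$. We first show that every $g\in\Lambda$ vanishes along $\lfloor B\rfloor$.

Logarithmic forms pull back to logarithmic forms, and the pairing
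$$\Omega_Y^{p}(\log(W+Q))\otimes\Omega_Y^{n-p}(\log(W+Q))\to\mathcal O(K_Y+W+Q)$$
is perfect. So $\omega$, viewed as a section of $h^*\Omega_Y^p(\log(W+Q))\otimes L_0$, vanishes along $(W+Q)-(W+Q)_{\rm red}$. This divisor is at least $\lfloor B\rfloor$.

The bundle $\mathcal E=\hat\Omega_Y(\log(W+Q))$ has a presentation (3.1), obtained from that of $\hat\Omega_Y$ as follows. If $Q$ is linear, replace the generator $dQ$ by $dQ/Q$. Add the generator $dW/W$, and add the relation $dW=W\cdot dW/W$ of degree $d$.

By (7.1), Lemma 3.1 applies to $K_{V^+}+2P-\lfloor B\rfloor$. Hence $\omega$ has a lift to $\Lambda^p\mathcal B\otimes\mathcal O(L_0-\lfloor B\rfloor)$. This lift and $\tilde\omega$ both give lifts to $\Lambda^p\mathcal B\otimes L_0$.

The bundle $\mathcal A\otimes\Lambda^{p-1}\mathcal B\otimes L_0$ is a sum of line bundles $K_{V^+}+2P+jH$ with $j\le r+1$. These have no sections by (7.1). By Lemma 3.2(2), the two lifts coincide. Comparing the coefficients that involve no logarithmic generator, we obtain
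$$\operatorname{div}g\ge\lfloor B\rfloor\qquad\text{for all nonzero }g\in\Lambda. \tag{7.2}$$

Put $\delta=\varepsilon+200/n=O(r/n)$. We claim that on $V$
$$\operatorname{div}g\ge R-\delta\mathcal K. \tag{7.3}$$
Let $E\subset V$ be a prime divisor. There are three cases.

* If $a_E=0$, then $\operatorname{ord}_ER=0$ and there is nothing to prove.
* If $a_E>n/200$, then (7.2) and $w_E\le a_E$ give
$$\operatorname{ord}_Eg>\tfrac12(w_E+q_E)-\varepsilon w_E-1\ge\operatorname{ord}_ER-\delta a_E.$$
* Suppose $0<a_E\le n/200$. The corresponding divisor on $\tilde Y$ has centre of codimension at most $a_E+1$ in $Y$. That centre is swept out by the $k$-dimensional family of subvarieties $h(E)$, so $\operatorname{codim}_Yh(E)\le a_E+1+k\le b$. Apply Lemma 6.1 on $V^+$, with $\Gamma=\operatorname{div}g-\lfloor Q/2\rfloor$ and $\Delta=\{Q/2\}+\Delta_P$, where $\Delta_P\sim_{\mathbb Q}2P$ is general. It gives $\operatorname{ord}_Eg>\frac12(w_E+q_E)-1$. By integrality, $\operatorname{ord}_Eg\ge\operatorname{ord}_ER$.

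This proves (7.3). On $V$ we have
$$\operatorname{div}g\sim(K_V+eH-R)+R+2P+(r-p)H.$$
Subtract the fixed part of $\Lambda$ and use (5.1), (5.2) and (7.3). The result is
$$\operatorname{Mov}(\Lambda)\cdot\gamma<r-p+2P\cdot\gamma+\delta(2r+1).$$
The last term is at most $\eta$ for a suitable $C_1$. ∎

Taking $P=0$ proves $k<r+\eta$. It remains to exclude $k=r$ when $\eta\le1/3$. Assume that we are in this case. After enlarging $C_1$, we may also assume $e>2r^2+r$.

### The fibre is a linear section

Consider $\Lambda$ for $P=0$. If $\dim\Lambda\ge2$, Lemma 7.2 gives a pencil $P$ without fixed components and with $P\cdot\gamma<\eta$. Applying the lemma to this pencil gives $0<-1+3\eta$, which is false.

So $\dim\Lambda=1$. This means that
$$\tilde\omega\equiv g\,\omega_0\pmod{dQ},$$
where $\omega_0\in\bigwedge^r\mathsf U$ is constant and $\mathsf U$ is the space of linear forms modulo $dQ$.

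We claim that $\omega_0$ is decomposable. In case (D) this holds because the conormal form is decomposable.

In case (H), $\omega_0$ is decomposable modulo $dG(x)$ for general $x$ in the cone over $h(V)$. The Gauss map of $Y$ is finite, so the closure of the set of these vectors $dG(x)$ is a cone $\mathcal C\subset\mathsf U$ of dimension at least $n-r>2r$. By closedness, $\omega_0$ is decomposable or zero modulo every nonzero $u\in\mathcal C$. Each Plücker relation for $\omega_0$ involves only $2r$ linear functionals on $\mathsf U$, and these have a common nonzero zero in $\mathcal C$. Hence all Plücker relations hold, which proves the claim.

Write $\omega_0=d\ell_1\wedge\dots\wedge d\ell_r$. Comparison with the conormal form shows that each $d\ell_i$ restricts to a multiple of $dQ$ on the cone over $h(V)$. If $Q=1$, then $\ell_i$ vanishes on $h(V)$. If $Q$ is linear, then $\ell_i/Q$ is constant on $h(V)$. In both cases $h(V)$ is a component of $Y\cap\Pi$, for a linear space $\Pi$ of codimension $r$.

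We will show that $Y\cap\Pi$ is normal, hence equal to $h(V)$, and that
$$A_{Y\cap\Pi}(E)>\tfrac12(w_E+q_E)\qquad\text{for all prime divisors }E\subset V. \tag{7.4}$$
This finishes the proof. Indeed, (7.4) and integrality give $K_{V/(Y\cap\Pi)}\ge R$. Since $K_{Y\cap\Pi}=-eH$, the divisor $K_V+eH-R$ is then effective, contradicting (5.1).

### Proof of (7.4) in case (D)

Here $\Pi=\mathbb P^{e-1}$. We can write $\mathcal K=K_{V/\Pi}+h^*D$, where $D=h_*\mathcal K$ is effective of degree $r$. Put
$$\Theta=\Bigl(\frac12-\frac1{4r}\Bigr)W|_\Pi+\frac1{2r}D.$$

The Gauss map of $W$ is finite, so $\dim\operatorname{Sing}(W\cap\Pi)\le r-1$. Away from this set, $\Theta$ has multiplicity less than one. Hence the subscheme $Z$ defined by $\mathcal J(\Theta)$ has dimension at most $r-1$.

We have $\deg\Theta=e-\frac e{2r}+\frac12<e-r$. Nadel vanishing therefore gives $\chi(\mathcal O_Z(j))=0$ for $j=-1,\dots,-r$. So the Hilbert polynomial of $Z$ is zero, and $(\Pi,\Theta)$ is klt. For every $E$ we now have
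$$A_\Pi(E)>\Bigl(\frac12-\frac1{4r}\Bigr)w_E+\frac{\operatorname{ord}_ED}{2r},\qquad A_\Pi(E)+\operatorname{ord}_ED=a_E+1\ge w_E.$$
Eliminating $\operatorname{ord}_ED$ gives $A_\Pi(E)>w_E/2$.

### Proof of (7.4) in case (H)

We show that every section of $Y$, or of the divisor $W\subset Y$, by a linear space $\Pi'$ of codimension at most $r+1$ is a normal complete intersection with canonical singularities. By inversion of adjunction, $(Y\cap\Pi,W)$ and $(Y\cap\Pi,Q)$ are then plt. Their average is klt, which gives (7.4).

For $x\in\Pi'$, consider the quadratic Taylor terms of $G|_{\Pi'}$ and $W|_{\Pi'}$ at $x$, in a standard affine chart. The condition that some nontrivial combination of them has rank less than $20$ has codimension at least $(n-r-20)^2/2-1$. The pairs $(x,\Pi')$ depend on at most $(r+2)(n+2)$ parameters. Since $n\gg r$, the condition never holds for general $(G,W)$.

So each singularity of such a section is of one of two kinds. The first is a hypersurface double point of large rank, which is rational. The second is a singularity that degenerates to its tangent cone, an intersection of two quadrics whose pencil has rank at least $20$ everywhere. After removing the common vertex, this is the cone over a Fano intersection of two quadrics with only singularities of the first kind. Such a cone has rational singularities, and so does any deformation of it [El]. Finally, Gorenstein rational singularities are canonical.

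This completes the proof of Theorem 7.1. ∎

## 8. Proof of Theorem B

**Lemma 8.1.** *Let $n\gg r$. If a very general hypersurface of dimension $n$ and index $r$ has a uniruled fibration with base of dimension $k$, then so does a double cover $X$ as in case (H).*

*Proof.* We may assume that the coefficients of the hypersurface are algebraically independent over $\mathbb Q$. Choose $G$, $W$ and, if it is linear, $Q$ with algebraically independent coefficients. The hypersurface
$$X_t=\{QG^2=t^2W\}$$
over $\overline{\mathbb C(t)}$ also has algebraically independent coefficients. A field isomorphism $\mathbb C\cong\overline{\mathbb C(t)}$ identifies the two hypersurfaces. Thus $X_t$ has a uniruled fibration $X_t\dashrightarrow S$ with $\dim S=k$, defined over a finite extension $\mathbb K$ of $\mathbb C(t)$.

On an affine chart where $Q\ne0$, the equations
$$y^2=QW,\qquad QG=ty$$
define a model of $X_t$ whose fibre at $t=0$ is an open subset of $X$. Choose a place of $\mathbb K$ over $t=0$. The special fibre defines a discrete valuation of $\mathbb K(X_t)$ with residue field $\mathbb C(X)$.

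The extension $\mathbb K(X_t)/\mathbb K(S)$ has transcendence degree $n-k$. The corresponding extension of residue fields therefore has transcendence degree at most $n-k$. So there are $u_1,\dots,u_k\in\mathbb K(S)$ whose residues are algebraically independent over $\mathbb C$. They define a rational map $u$ from the model to $\mathbb A^k$, which is regular at a general point of the special fibre and dominant on that fibre.

The components of the general fibres of $u|_{X_t}$ are fibres of the given fibration, and so are covered by rational curves. A general point $x\in X$ is a specialization of a general point of $X_t$. In a projective completion of the model, specialize a rational curve through that point on which $u$ is constant. The limit has a rational component through $x$ on which $u$ is constant. Thus the general fibres of $u|_X$ are uniruled, and the Stein factorization of $u|_X$ is the required fibration. ∎

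By Lemma 8.1, the conclusions of Theorem 7.1 hold for very general hypersurfaces, as well as for all smooth double spaces, whenever $n\ge C_0r$. There are three cases.

* If $n\ge C_0r$ and $\eta\le1/3$, then $\dim S\le r-1$.
* If $n\ge C_0r$ and $\eta>1/3$, then $\dim S<r+\eta<r-1+4C_1r^2/n$.
* If $n<C_0r$, then $\dim S\le n<C_0^2r^2/n$.

Theorem B follows with $C=\max(4C_1,C_0^2)$. ∎
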